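\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}

\renewcommand{\o}{{\mathcal O}}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\proj}{\operatorname{Proj}}
\newcommand{\supp}{\operatorname{Supp}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\pic}{\operatorname{Pic}}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\dlog}{\operatorname{dlog}}

\begin{document}

\title{Hulls and stable surfaces over $\z$}
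\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Fix a positive integer $a$. A {\it stable pair} over an algebraically closed field is a connected, projective, semi-log-canonical surface pair $(X,\Delta)$ such that $a\Delta$ is an integral divisor and $K_X+\Delta$ is ample. Its {\it volume} is $(K_X+\Delta)^2$. In characteristic 0 the stable pairs of a given volume have a projective coarse moduli space, the KSBA space \cite{KSB, Ale, book}. The moduli space of stable curves is projective over $\z$, and we ask for the same in dimension 2.

There are two difficulties in residue characteristic $p$. The usual construction of a limit starts with semistable reduction, which we do not have at our disposal. Also, when a limit is found, its special fiber need not be known to be $S_2$. For surfaces the vanishing theorems that give $S_2$ require $p>5$ \cite{ABP}. One dimension higher the property is false.

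\begin{thm}\cite[Theorem 1]{3folds}
For every $p>0$, the moduli theory given by flat families of stable 3-fold pairs is not proper in characteristic $p$.
\end{thm}

Koll\'ar suggests in \cite{3folds} that a proper moduli space may still exist, provided that one admits fibers which become stable only after normalization. We carry this out for surfaces, using the hull of \cite{hulls}. A family is called {\it hull-stable} if the hulls of its fibers are stable pairs; see (\ref{fam}) for the exact conditions. The hulls are not required to form a flat family.

\begin{thm}\label{main}
Fix $a$ and $v>0$. There is a scheme $M$, projective over $\z$, whose points over any algebraically closed field $k$ are the isomorphism classes of stable pairs of volume $v$ over $k$. It has the following properties.
\begin{enumerate}
\item For a hull-stable family of volume $v$ over a reduced, excellent scheme $S$, the map $s\mapsto [X_s^H,\Delta_s]$ is given by a morphism $S'\to M$, where $S'\to S$ is a finite universal homeomorphism.
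\item There is a hull-stable family over a projective $\z$-scheme $T$ whose moduli map is a surjective morphism $T\to M$. A power of its CM line bundle is the pull-back of an ample line bundle on $M$.
\item There is a finite universal homeomorphism from $M_\q$ to the KSBA space.
\end{enumerate}
Properties (1--2) determine $M$ up to universal homeomorphism.
\end{thm}

No prime is excluded, and the theorem is unconditional. It is a statement about the coarse space. We do not claim that the stack of flat families with $S_2$ fibers is proper, and we do not put a canonical scheme structure on $M$.

The earlier results all need $p>5$. Without boundary, the moduli stack exists and is separated over $\z[1/30]$ \cite{BMP}, and proper subspaces of the coarse space are projective in characteristic $p>5$ \cite{Pat}. Properness is proved for $p$ large in terms of $v$ in \cite{HK, Chu}; see also \cite{BMP} for limits of smooth surfaces. Over $\z[1/30]$ it is proved in \cite{ABP} under the assumption of locally stable reduction, using the gluing theory of \cite{Pos1, Pos2}.

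Since the Hilbert function of the hulls is not known to be constant, we cannot start with a quotient of a Hilbert scheme. Instead we extend families over projective bases (\ref{ext}), prove that the CM line bundle is semiample (\ref{semiample}), and obtain $M$ from its invariant sections.

The limits are constructed from the sup norm on pluricanonical forms given by Temkin's K\"ahler seminorm \cite{Tem}. The point is that its unit ball is a definable lattice. Over a DVR this gives stable reduction (\ref{red}), in the form conjectured in \cite{Chu}. Over a larger base it gives a vector bundle (\ref{bundle}). The use of definability and of coarsenings of valuations is inspired by \cite{HL}. The bound on the components of a special fiber is taken from \cite{Chu}, the Frobenius argument in (\ref{frob}) from \cite{MS}, and the last step follows the methods of \cite{Keel, CT}. The minimal model program and the quotients that we need are treated at the end.

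\subsection*{Hull-stable families}

We use the terminology of \cite{sing}; in characteristic 2 a node may be inseparable. We write $L$ for the log canonical divisor and view sections of $mL$ as rational pluricanonical forms. A {\it trait} is the spectrum of a complete DVR with algebraically closed residue field.

\begin{say}[Hulls]\label{hull}
Let $X$ be a projective scheme over a field, all of whose irreducible components have dimension 2. Its {\it hull} is $X^H:=\spec_X\o_X^{[**]}$. Thus $\o_{X^H}=j_*\o_U$, where $j:U\to X$ is any $S_2$ open subset with finite complement \cite{hulls}. It is finite over $X$.

Suppose that $X$ is a reduced geometric fiber of a normal, excellent scheme that is equidimensional over a regular base. By Grothendieck's connectedness theorem \cite[XIII.2.1]{SGA}, the punctured henselizations of $X$ at closed points are connected. Hence $X^H\to X$ is a universal homeomorphism. In characteristic $p$, finite universal homeomorphisms factor a power of the Frobenius, so they do not affect $\pic\otimes\,\q$ or semiampleness.
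\end{say}

\begin{defn}\label{fam}
A {\it hull-stable family} over a reduced, excellent scheme $S$ consists of
\begin{enumerate}
\item a flat, projective morphism $f:X\to S$ of pure relative dimension 2 and an $f$-ample line bundle $\cL$,
\item an open subset $U\subset X$, with Gorenstein fibers and with finite complement in each fiber of $f$, and a relative effective Cartier divisor $a\Delta$ on $U$,
\item an isomorphism $\cL|_U\cong\omega_{U/S}^{\otimes r}(r\Delta)$, for some even multiple $r$ of $a$,
\end{enumerate}
such that $(X_s^H,\Delta_s)$ is a stable pair for every geometric point $s$. We are free to shrink $U$ and to replace $\cL$ by a power. These families are preserved by base change.

The {\it CM line bundle} is the Deligne pairing $\lambda:=\langle\cL,\cL,\cL\rangle$ \cite{Duc}. It commutes with base change, and its degree on a curve $C$ is $(\cL^3\cdot X_C)$. It is unchanged by a finite modification of $X$ that is flat over $S$ and is an isomorphism outside a subset finite over $S$. In particular the line $\lambda_s$ depends functorially on $(X_s^H,\Delta_s)$. We denote the total space of $\lambda^{-1}$ by $\LL$.
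\end{defn}

\begin{prop}\label{unique}
Let $X\to\spec R$ be a hull-stable family over a trait. Let $\bar X$ be its normalization and $B$ the sum of the conductor and of $\Delta$.
\begin{enumerate}
\item $(\bar X,B+\bar X_0)$ is log canonical.
\item Given two such families, an isomorphism between the stable pairs over the geometric generic point specializes to one over the closed point. The induced isomorphism of CM lines also specializes.
\end{enumerate}
\end{prop}

Proof. The map $\bar X\to X$ is an isomorphism at the generic points of $X_0$, and $r(K_{\bar X}+B)$ is the pull-back of $\cL$. So adjunction from $(\bar X,B+\bar X_0)$ to the normalization of $\bar X_0$ gives the normalization of the stable pair $(X_0^H,\Delta_0)$, which is log canonical.

By \cite[Theorem 9]{relmmp} there is a projective, birational $g:Y\to\bar X$ such that $(Y,\Theta)$ is dlt and $K_Y+\Theta$ is $g$-nef. Here $\Theta$ is the birational transform of $B+\bar X_0$ plus the reduced exceptional divisor. Write $K_Y+\Theta+G=g^*(K_{\bar X}+B+\bar X_0)$. By the negativity lemma $G$ is effective and its support is a union of fibers of $g$. If $G\neq0$ then it meets the birational transform $P$ of some component of $\bar X_0$. A curve in $P\cap\supp G$ lies on two components of $\lfloor\Theta\rfloor$. It therefore has coefficient 1 in the different of $\Theta$, and coefficient $>1$ in the different of $\Theta+G$. This is impossible, proving (1).

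For (2) we may extend $R$, so that the isomorphism is defined over the generic point. By (1) and the uniqueness of log canonical models, $X_1$ and $X_2$ have the same normalization. Thus the closure $X'\subset X_1\times_RX_2$ of the graph is finite over both $X_i$. It is an isomorphism over the points of codimension $\leq1$, hence over the $S_2$ schemes $U_i$. This identifies the special fibers outside finite sets, so it identifies their hulls. The two line bundles agree on the $S_2$-hull of $X'$, hence their Deligne pairings agree.\qed

\begin{cor}\label{closed}
Consider hull-stable families over $S_1$ and $S_2$ with the same $r$, where $S_2$ is of finite type over $\z$. The pairs $(s_1,s_2)$ with isomorphic stable pairs form a closed subset of $S_1\times_\z S_2$. The pairs of vectors that correspond to each other under some isomorphism form a closed subset $\cR\subset\LL_1\times_\z\LL_2$.
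\end{cor}

Proof. After stratifying the $S_i$ and taking finite radicial covers of the strata, the hulls form flat families. Their Isom scheme is of finite type, so both sets are constructible. They are closed under specialization by (\ref{unique}.2).\qed

\subsection*{Lattices}

In this section $K$ is a complete, discretely valued field with algebraically closed residue field. We fix a pair $(X,\Delta)$ over $K$ which becomes a normal stable pair of volume $v$ over the algebraic closure $\bar K$.

\begin{defn}\label{lcmodel}
The {\it log canonical model} of $(X,\Delta)$ over $K$ is the normal, flat, projective model $\cX\to\spec\o_K$ such that $(\cX,\Delta+\red\cX_0)$ is log canonical and
$$
L:=K_{\cX/\o_K}+\Delta+\red\cX_0-\cX_0
$$
is ample. We call it a {\it stable model} if $\cX_0$ is reduced.

A stable model is a hull-stable family. Indeed, by \cite[2.31]{sing}, at a point of codimension 1 either $\cX_0$ is regular, or it has a node that does not lie on $\Delta$. The hull is connected by (\ref{hull}), and semi-log-canonical by adjunction. By (\ref{unique}.1), stable models are preserved by base change.
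\end{defn}

\begin{thm}\label{red}
$(X,\Delta)$ has a stable model over a finite extension of $K$.
\end{thm}

In residue characteristic 0 this is part of the properness of the KSBA stack \cite[8.2]{book}. In residue characteristic $p$, log canonical models exist by (\ref{mmp}). So, in either case, we may assume that they exist over all finite extensions of $K$. The lemmas below are used in both cases, and the proof is completed in (\ref{red.pf}).

\begin{say}[Constants]\label{const}
Write $\cX_0=\sum e_iS_i$. Adjunction turns the normalization of $S_i$ into a log canonical pair with ample log canonical divisor, say of volume $v_i$. Its coefficients lie in a DCC set that depends only on $a$, and $\sum e_iv_i=v$.

By \cite[Theorems 1--2]{HK}, the volumes of semi-log-canonical models of dimension 2 with coefficients in a DCC set form a DCC set, and for a given volume a fixed multiple of the log canonical divisor is very ample. Both statements are uniform in the field. Hence there are finitely many possibilities for the $v_i$. Moreover there is an even multiple $r$ of $a$, depending only on $a,v$, such that $rL$ is very ample on all these pairs and on all stable pairs of volume $v$.

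Set $d:=r^2v$, $m:=nr$ and $V:=H^0(X_{\bar K},mL)$. Here $n$ is any integer that is large in terms of $a,v$. Implicit constants depend only on $a,v$.
\end{say}

\begin{say}[Norms]\label{norms}
A {\it lattice} in $V$ is the $\o_{\bar K}$-span of a basis. We identify it with the norm for which this basis is orthonormal.

A {\it divisorial point} is a valuation $x$ of $\bar K(X)$, extending that of $\bar K$, which is centered at a generic point of the special fiber of some model. By the reduced fiber theorem \cite{BLR}, over some finite extension $K'$ it is given by a component of multiplicity 1 on a normal model. We then say that $K'$ {\it splits} $x$. The model is smooth there; let $\omega$ generate its relative canonical sheaf, and set $|s|_x:=|s/\omega^m|(x)$ for $s\in V$.

Let $\eta=\dlog g_1\wedge\dlog g_2$ be nonzero. Multiplying the $g_i$ by constants, we can make them units at $x$. Therefore
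$$
|s|_x\leq|s/\eta^m|(x).\eqno{(\ref{norms}.1)}
$$
Equality holds if the residues of the $g_i$ form a separating transcendence basis. Put
$$
\|s\|:=\sup\nolimits_x|s|_x\quad\mbox{and}\quad\Lambda:=\{s\in V:\|s\|\leq1\}.
$$
The supremum is finite. To see this, take a log resolution of $(X,\Delta)_{\bar K}$. On it $s$ is a section of the $m$th log canonical sheaf, which is locally generated by forms $\eta^m$. Now use (\ref{norms}.1) and the compactness of the Berkovich space.

The log canonical model $\cX$ gives another norm. Let $\Xi_K$ be the finite set of divisorial points that lie over the components $S_i$. For $x$ over $S_i$, let $\theta_x$ generate $mL$ at the generic point of $S_i$, and set
$$
\|s\|_K:=\max\nolimits_{x\in\Xi_K}|s/\theta_x|(x).
$$
Let $\cX'$ be a normalized base change of $\cX$ with reduced special fiber. The sections of the pull-back of $mL$ to $\cX'$ generate the unit ball $\Lambda_K$ of this norm, so $\Lambda_K$ is a lattice.
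\end{say}

\begin{lem}\label{compare}
(1) $\|s\|_K\leq\max_{x\in\Xi_K}|s|_x$. \ (2) If $K$ splits $x$ then $|s|_x\leq\|s\|_K$.

In particular, $\|s\|=\sup_{K'}\|s\|_{K'}$, where $K'$ runs through the finite extensions of $K$.
\end{lem}

Proof. (1) We need that $|\theta_x|_x\geq1$. Let $e$ be the multiplicity of the component under $x$. The completed local ring of $\cX$ along it is $A_0[t]/(g)$, where $A_0$ is formally smooth over $\o_K$ and $g$ is an Eisenstein polynomial of degree $e$. Let $\omega_0$ generate the canonical module of $A_0$. The canonical module of $A_0[t]/(g)$ is generated by the residue $\rho$ of $\omega_0\wedge dt/g$, so we may take $\theta_x=(t^{e-1}\rho)^m$.

Choose $K'$ that splits $x$ and contains an element $y$ with $|y|=|t|(x)$. Then $z:=t/y$ is a root of the monic polynomial $h(z):=y^{-e}g(yz)$, whose coefficients lie in $A_0':=A_0\otimes\o_{K'}$. The canonical module of $A_0'[z]/(h)$ is generated by the residue of $\omega_0\wedge dz/h$, which is $y^{e-1}\rho$. It contains the canonical module of the normalization. Thus $y^{e-1}\rho$ has norm $\geq1$ at $x$, and so does $t^{e-1}\rho$.

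(2) Since $(\cX,\Delta+\red\cX_0)$ is log canonical, local generators of multiples of $L$ are regular pluricanonical forms along any divisor over $\cX_0$ that has multiplicity 1. So $|s|_x$ is at most the norm of $s$ at $x$ in the model metric given by $L$. The latter takes its maximum on $\Xi_K$, because $\cX'$ is normal.\qed

\begin{lem}\label{count}
Let $Z$ be the closure of $X_{\bar K}$ in the projective space $\p(\Lambda_K)$.
\begin{enumerate}
\item The points $x\in\Xi_K$ are centered at the generic points of distinct components $Z_x\subset Z_0$, and $Z$ is generically smooth along these. Each $Z_x$ has degree $>n^2/2$, and the rest of the cycle $[Z_0]$ has degree $<n^2/2$.
\item If $\cX$ is a stable model then, outside a finite subset of $\cX_0$, the sheaf $\o_\cX(mL)$ is invertible, and its global sections generate it and define an injective, unramified map.
\end{enumerate}
\end{lem}

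We call the $Z_x$ the {\it main} components.

Proof. Let $P_x$ be the normalization of the component of $\cX'_0$ that corresponds to $x$. It is finite over the normalization of some $S_i$, so $rL$ restricts to an ample, globally generated Cartier divisor $H_x$ on it. The numbers $d_x:=H_x^2$ add up to $d$. Reduction modulo the maximal ideal maps $\Lambda_K$ onto a subspace $V_x\subset H^0(P_x,nH_x)$, and $\Lambda_K/\mm\Lambda_K\to\bigoplus V_x$ is injective. Let $Z_x\subset Z_0$ be the image of $P_x$ under $V_x$; set $\deg Z_x=0$ if it is not a surface. We claim that
$$
2\dim V_x-4nd-2\leq\deg Z_x\leq n^2d_x.\eqno{(\ref{count}.3)}
$$
The second inequality is clear. For the first, let $\Gamma$ be the support of a general member of $|H_x|$. By Bertini it is irreducible, nef and contained in the smooth locus. The flag given by $\Gamma$ and a smooth point of it defines a valuation with values in $\z^2$. It maps $V_x\setminus\{0\}$ onto a set $A\subset[0,nd]^2$ with $\dim V_x$ elements. If $A$ lies on a line then $|A|\leq nd+1$ and we are done. Otherwise the Hilbert function of $Z_x$ is at least $j\mapsto|jA|$, where $jA$ is the $j$-fold sumset. By \cite{Kho}, $\deg Z_x$ is then at least twice the area of the convex hull of $A$, measured in the affine lattice generated by $A$. There are at most $4nd$ lattice points on the boundary, so Pick's formula gives (\ref{count}.3).

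The kernel of $\Lambda_K\to V_x$ depends only on $Z_x$. Choose one $x$ for each of the distinct $Z_x$ and sum (\ref{count}.3) over these. Since $\dim V\geq n^2d/2-O(n)$, we get that the distinct $Z_x$ have total degree $\geq n^2d-O(n)$. On the other hand $\deg Z_0=n^2d$. For large $n$ this forces that no $x$ was omitted, that $\deg Z_x\geq n^2d_x-O(n)$, and that $[Z_0]-\sum[Z_x]$ has degree $O(n)$. In particular each $Z_x$ has multiplicity 1, proving (1).

In case (2), the Hilbert polynomials of $X$ and $\cX_0$ agree for Cartier multiples of $L$, and those of $\cX_0$ and $\cX_0^H$ differ by a constant. By boundedness, the reduction of $\Lambda_K$ is thus a subspace of $H^0(\cX_0^H,mL)$ whose codimension $c$ is bounded independently of $n$. Call a subscheme of length $\leq2$ bad if this subspace does not surject onto it. If $n\geq2c+1$ then $|mL|$ separates all subschemes of length $\leq 2c+2$, so there cannot be $c+1$ disjoint bad subschemes. Remove the supports of a maximal disjoint collection, and the finitely many points outside $U$.\qed

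\begin{say}[Charts]\label{charts}
We next describe $\Lambda$ in a way that makes sense over any algebraically closed field $F$ with a nontrivial valuation ring $\o$, of arbitrary rank.

A {\it chart} is a triple $f_i=s_i/s_0$, with $s_0,\dots,s_3\in V$, that maps $X$ birationally onto a surface $(P=0)\subset{\mathbb A}^3$. We scale $P\in\o[z_1,z_2,z_3]$ to have nonzero reduction $\bar P$. A {\it point} of the chart is a component of $(\bar P=0)$ along which $\partial\bar P/\partial z_3$ is not identically zero. It gives a valuation $x$ of $F(X)$. Set $|s|_x:=|s/(df_1\wedge df_2)^m|(x)$, and let $\Lambda(\o)$ be the set of those $s\in V$ with $|s|_x\leq1$ at all points of all charts.

We use Robinson's theorem \cite{Rob}; see also \cite[Chapter 2]{HL}. The theory of algebraically closed, nontrivially valued fields eliminates quantifiers, and it is complete once the characteristics of the field and of the residue field are fixed. It follows that a definable subset of the value group is a finite union of points and intervals, with end points in the value group or at infinity.

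The condition $s\in\Lambda(\o)$ is first order, uniformly in algebraic families of pairs. Indeed, write $s/(df_1\wedge df_2)^m=G/G'$ with polynomials of bounded degree. The points of the chart are the extensions of the Gauss valuation of $F(f_1,f_2)$ that satisfy $|f_3|\leq1$ and $|\partial P/\partial z_3|=1$. Consider the assertion that $|G|\leq|G'|$ at all roots $z_3$ of $P(z_1,z_2,\cdot)$ satisfying these two conditions. It is equivalent to a Boolean combination of inequalities between absolute values of polynomials in $z_1,z_2$ and the coefficients of $P,G,G'$. At the Gauss valuation, each of these absolute values is the maximum over the coefficients with respect to $z_1,z_2$.
\end{say}

\begin{lem}\label{lattice}
$\Lambda=\Lambda(\o_{\bar K})$, and it is a lattice.
\end{lem}

Proof. A point of a chart is a divisorial point, and the two definitions of $|s|_x$ agree. Conversely, let $x\in\Xi_{K'}$. By (\ref{count}.1), four general elements of $\Lambda_{K'}$ define a finite map $Z\to\p^3$ that is a closed embedding over the generic point of the image of $Z_x$. For a general choice $\partial\bar P/\partial z_3$ does not vanish there. So $x$ is a point of a chart, and the equality follows from (\ref{compare}).

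For $s\neq0$ the set $\{|c|:s\in c\Lambda\}$ is definable. Its end point $\|s\|$ therefore lies in $|\bar K^*|$. Thus $\Lambda$ is the unit ball of a norm with values in the value group. This is a first order property, so it persists in a maximal immediate extension of $\bar K$. That field is spherically complete, hence over it the norm has an orthonormal basis. The existence of such a basis is again first order, so there is one over $\bar K$.\qed

\begin{say}[Proof of (\ref{red})]\label{red.pf}
For a finite, nonempty set $\Xi$ of divisorial points, $\|\cdot\|_\Xi:=\max_{x\in\Xi}|\cdot|_x$ is the norm of a lattice. These norms increase with $\Xi$ to $\|\cdot\|$, so their determinants converge. Any two lattices have a common orthogonal basis. Hence, for $\Xi\subset\Xi'$, the ratio of the two norms is bounded by the ratio of the determinants. The convergence is thus uniform. By (\ref{compare}) there are finite extensions $K_i$ such that $\|\cdot\|_{K_i}\to\|\cdot\|$ uniformly.

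Let $y_1,\dots,y_l$ be the divisorial points over the components of the special fiber of the closure of $X_{\bar K}$ in $\p(\Lambda)$. We claim that
$$
\|s\|=\max\nolimits_j|s|_{y_j}\quad\mbox{for every }s\in V.\eqno{(\ref{red.pf}.1)}
$$
The lattices $\Lambda_{K_i}$ define Fubini--Study metrics on $mL$, which converge uniformly to the one defined by $\Lambda$. So their Chambert-Loir measures $\mu_i$ converge weakly to the measure $\mu$ of $\Lambda$ \cite{CL, Gub}. Here $\mu$ is supported on the $y_j$, and, by (\ref{count}.1), $\mu_i$ has mass $\geq1$ at each point of $\Xi_{K_i}$. Hence any neighborhood of $\{y_1,\dots,y_l\}$ in the Berkovich space contains $\Xi_{K_i}$ for $i\gg1$.

Choose $\eta_j$ for which (\ref{norms}.1) is an equality at $y_j$. Apply the above to the union of the open sets $\{|s/\eta_j^m|<|s|_{y_j}+\epsilon\}$. By (\ref{compare}.1) and (\ref{norms}.1), we get that $\|s\|_{K_i}<\max_j|s|_{y_j}+\epsilon$ for $i\gg1$. This proves (\ref{red.pf}.1).

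Now let $K'$ split all the $y_j$. Then $\Lambda_{K'}=\Lambda$ by (\ref{compare}) and (\ref{red.pf}.1). By (\ref{count}.1) every point of $\Xi_{K'}$ is one of the $y_j$, so it is split by $K'$. That is, the log canonical model over $K'$ has reduced special fiber.\qed
\end{say}

Since stable models commute with base change, (\ref{compare}) also shows that $\Lambda$ is generated by $H^0(\cX,mL)$ for any stable model $\cX$.

\subsection*{Extension of families}

\begin{thm}\label{ext}
Let $F$ be the algebraic closure of a finitely generated field and $(X,\Delta)$ a stable pair over $F$. Then $(X,\Delta)$ is the geometric generic fiber of a hull-stable family over an integral scheme $S$ that is projective over $\z$. We can arrange that the family is a KSBA family over $S_\q$.
\end{thm}

In this section we treat the case when $X$ is normal.

A {\it base} is a normal, integral, projective $\z$-scheme $S$ whose function field is a subfield of $F$ over which $F$ is algebraic and $(X,\Delta)$ is defined. We freely replace a base by an alteration. Thus we can make it regular \cite{dJ1}, flatten subschemes \cite{RG}, and assume that $(X,\Delta)$ extends to a KSBA family over $S_\q$.

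A {\it test trait} is a dominant morphism $\spec R\to S$ from a trait, over which $(X,\Delta)$ has a stable model $\cX_R$. By (\ref{red}), every dominant morphism from a trait is a test trait after a finite extension. In particular, every point of $S$ is the center of one.

\begin{prop}\label{bundle}
For $m$ as in (\ref{const}) there is a base $S$ and a vector bundle $\Lambda_S$ with generic fiber $H^0(X,mL)$, such that $\Lambda_S\otimes R=H^0(\cX_R,mL)$ for every test trait.
\end{prop}

Proof. Spread $(X,\Delta)$ out to a family with normal, stable fibers over an affine open subset $W$ of a base. We may assume that $V$ has a basis $e^0$ which is a basis of the sections on every fiber. Consider the following statements about an algebraically closed valued field $(F',\o')$.
\begin{enumerate}
\item For every $w\in W(F')$, the module $\Lambda(\o')$ of the fiber over $w$ is generated by a basis of $V$.
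\item If $w\in W(\o')$ then $e^0$ is such a basis.
\end{enumerate}
These are first order sentences. They hold for the fields $\bar K$ of the previous section, which realize all pairs of characteristics. So they hold for every nontrivially valued $F'$.

For a basis $e$ of $V$ over $F$, let $\Omega_e$ consist of the trivial valuation and of those valuation rings $\o\subset F$ for which $e$ generates $\Lambda(\o)$. By (1) these sets cover the Riemann--Zariski space of $F$. By (2), $\Omega_e$ contains all valuations centered on some dense open subset of a base. Together with quantifier elimination, this shows that $\Omega_e$ is constructible.

We claim that $\Omega_e$ is open. It is enough to check that it is closed under generization, that is, $\Lambda(\o')=\o'\cdot\Lambda(\o)$ for nontrivial valuation rings $\o\subsetneq\o'$. A point $x$ of a chart over $\o$ coarsens to a point $x'$ of the same chart over $\o'$, and $|s|_{x'}$ is the image of $|s|_x$.

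Conversely, let $x'$ be a point of a chart over $\o'$, given by a factor $Q$ of $\bar P$. Pick a closed point of $(Q=0)$ where $\partial\bar P/\partial z_3\neq0$. Translate it to the origin and replace $z_3$ by the linear part of $P$. We get that $\bar P=z_3+(\mbox{terms of degree}\geq2)$ over the residue field of $\o'$. Let $\epsilon$ be a unit of $\o'$ that is very small for $\o$. Replacing $P(z)$ by $\epsilon^{-1}P(\epsilon z)$, we get a chart over $\o$ whose equation reduces to $z_3$. It has a unique point $x$. As $Q$ vanishes at the origin, it is the factor that reduces to $z_3$, so $x$ coarsens to $x'$. These changes multiply $df_1\wedge df_2$ by a unit of $\o'$. So again $|s|_{x'}$ is the image of $|s|_x$.

It follows that $\Lambda(\o)\subset\Lambda(\o')$. Any other $s\neq0$ can be written as $c^2s_0$, where $s_0\in\Lambda(\o)\setminus\mm\Lambda(\o)$. If $c\notin\o'$ then $|cs_0|_x>1$ for some $x$, hence $|s|_{x'}>1$ and $s\notin\Lambda(\o')$. This proves the claim.

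The Riemann--Zariski space is quasi-compact, and it is the inverse limit of the bases. So finitely many $\Omega_e$ cover it, and they come from an open cover of some $S$. The transition matrices between the bases $e$ are invertible over every valuation ring in the overlaps, hence invertible on the overlaps in $S$. They define $\Lambda_S$. For a test trait that induces a nontrivial valuation on $F$, the extension $F\subset\bar K$ is elementary, so $\Lambda_S$ generates $\Lambda(\o_{\bar K})$. For the other test traits use (2).\qed

\medskip

The next step is to bound the Cartier index of the total spaces $\cX_R$. The bound in (\ref{const}) applies only to the hulls of their fibers.

\begin{say}[A nodal cover]\label{cover}
Choose $m$ such that $mL$ is also Cartier and relatively very ample on the KSBA family over $S_\q$. Let $Z\subset\p(\Lambda_S)$ be the closure of $X$. We may assume that $S$ is regular and $Z$ is flat over $S$. By \cite[5.9]{dJ2} we may also assume that there is an alteration $Y\to Z$ such that $Y\to S$ is a composite of two projective families of connected nodal curves, each with smooth generic fiber. Let $A$ be the pull-back of $\o_Z(1)$ to $Y$.

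The schemes $Y$ and $Y_R$ are normal. A geometric fiber $Y_s$ is Cohen--Macaulay and has normal crossings in codimension 1, so it is seminormal. Hence the reduced, connected Picard scheme of $Y_s$ is semiabelian \cite{Gei}. In particular, $\pic(Y_s)$ has only finitely many points of each given order.

Take a test trait with geometric center $s$. Let $\Sigma\subset\cX_R$ be the intersection of the members of $|mL|$. By (\ref{count}.2), $\Sigma$ is finite and $\cX_R\setminus\Sigma\to Z_R$ is quasi-finite. The closure of its graph is thus finite and birational over $Z_R$. So we get a morphism $g:Y_R\to\cX_R$, and
$$
M_R:=g^*(mL)=A+D_R,
$$
where $D_R$ is an effective $\q$-Cartier divisor with support $E_s:=g^{-1}(\Sigma)$. If $s$ has characteristic 0 then $D_R=0$.
\medskip

\ref{cover}.1 {\it Claim.} $E_s$ depends only on $s$. If $s'$ specializes to $s$ then $E_{s'}$ specializes into $E_s$.
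\medskip

Let $Y_R\to Y'_R\to Z_R$ be the Stein factorization. Then $g$ and $D_R$ descend to $Y'_R$, and $Y'_R$ is finite over $\cX_R\setminus\Sigma$. So the support of $D_R$ on $Y'_R$ is the union of those components of the special fiber that do not lie over main components of $Z_s$. Topologically, this special fiber is the Stein factorization of $Y_s\to Z_s$, and the main components are recognized by their degree (\ref{count}.1). This gives the first assertion. The second holds since a component of degree $<n^2/2$ specializes to such components.
\medskip

\ref{cover}.2 {\it Claim.} If $s$ has characteristic $p$, the class of $M_R|_{Y_s}$ in $\pic(Y_s)\otimes\q$ depends only on $s$.
\medskip

A curve in $Y_s$ is contracted by $g$ iff it lies in $E_s$ or has degree 0 for $A$. So the Stein factorization $Y_s\to Q$ of $g|_{Y_s}$ does not depend on $R$. The class of $M_R|_{Y_s}$ comes from $Q$, and it equals $A$ away from the finite image of $E_s$. Two such classes therefore agree on $Q^H$. Now $Q$ is universally homeomorphic to the special fiber of the Stein factorization of $g$, which is normal. So they agree on $Q$ by (\ref{hull}).
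\end{say}

\begin{prop}\label{divisor}
There is a $\q$-Cartier divisor $D$ on $Y$ such that $D|_{Y_R}=D_R$ for every test trait.
\end{prop}

Proof. Such a divisor is determined by the test traits centered at points of codimension 1, and it is zero over a dense open subset of $S$. So we may replace $S$ by its strict henselization at a closed point $s$. The residue field is then $\bar{\mathbb F}_p$. The functor $\pic_{Y/S}$ is a locally separated algebraic space, locally of finite type \cite[7.3]{Art}, and $Y\to S$ has a section.

Fix a test trait $R_0$ centered at $s$, and $N>0$ such that $NM_{R_0}$ is Cartier. Let $\Gamma\subset\pic_{Y/S}$ be the closure of the point $[NA]$ of the generic fiber. The line bundle $NM_{R_0}$ gives a point $\gamma_0\in\Gamma_s$. We show that it is isolated in $\Gamma_s$.

Let $\Gamma_0$ be an irreducible component of $\Gamma_s$ through $\gamma_0$. Any $\gamma\in\Gamma_0$ is the center of a dominant morphism $\spec R\to\Gamma$, which we may assume to be a test trait. It gives a line bundle on $Y_R$ that extends $NA$. On $Y_s$ this bundle is numerically equivalent to $\gamma_0$, hence to $NM_R$ by (\ref{cover}.2). Its difference from $NM_R$ is a vertical divisor, so it is a multiple of the fiber by Zariski's lemma. Thus $\gamma$ has the class (\ref{cover}.2), multiplied by $N$. Applying this to a closed point and to the generic point of $\Gamma_0$, we see that $\Gamma_0$ lies in a translate of the group of points of some finite order. This group is finite, so $\Gamma_0$ is a point.

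By Zariski's main theorem, the birational morphism $\Gamma\to S$ has a section through $\gamma_0$. It gives a Cartier divisor $NA+ND$ on $Y$, where $D$ is disjoint from the generic fiber. For every test trait centered at $s$, the difference $D|_{Y_R}-D_R$ is a multiple of the fiber, again by Zariski's lemma.

Let $P\not\subset E_s$ be a component of $Y_s$. At its generic point $Y\to S$ is smooth, so $ND$ is there the divisor of a rational function $u_P$ on $S$. For two such components, $u_P/u_{P'}$ is a unit in every test trait centered at $s$. Since $S$ is regular, it is a unit. Subtracting the divisor of $u_P$, we may assume that $D=0$ near the generic points of all such $P$.

Finally take any test trait, with center $s'$. A curve contracted by $g$ lies in $E_{s'}$ or is $A$-trivial. By (\ref{cover}.1) it specializes to curves of the same kind in $Y_s$, on which $A+D$ has degree 0. So $D|_{Y_R}-D_R$ is numerically $g$-trivial. Let $P'$ be a component of $Y_{s'}$ that is not contracted by $g$. It maps onto a main component of $Z_{s'}$. By the degree bounds in (\ref{count}.1), the specialization of the latter contains a main component of $Z_s$. Hence the specialization of $P'$ contains a component $P\not\subset E_s$, and both $D$ and $D_R$ vanish along $P'$. Now $D|_{Y_R}=D_R$ by the negativity lemma, applied to the Stein factorization of $g$.\qed

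\begin{say}[Proof of (\ref{ext}) for normal $X$]\label{ext.normal}
The divisor $A+D$ is semiample on each geometric fiber $Y_s$, since there it is pulled back from a stable model. Over $S_\q$ it equals $A$. So it is semiample over $S$ by (\ref{wit}.1), and there is an $N$ such that $NM_R$ is a globally generated Cartier divisor for all test traits.

Let $\delta$ be the degree of $Y\to Z$. Given $z\in\cX_R$, choose a section of $NM_R$ that vanishes nowhere on $g^{-1}(z)$. Its norm is a member of $|\delta NmL|$ that misses $z$. Thus, for $m':=\delta Nm$, the divisor $m'L$ is Cartier and globally generated on every $\cX_R$.

Apply (\ref{bundle}) with $m'$. Let $Z$ and $a\Delta$ now denote the closures in the new projective bundle. We may assume that both are flat over a regular $S$. For every test trait, $\cX_R\to Z_R$ is a finite morphism. By (\ref{count}.2) it is an isomorphism outside a finite set. So the hull of each geometric fiber of $Z$ is a stable pair. Let $U\subset Z$ be the open set where the fibers are Gorenstein and $a\Delta$ is a relative Cartier divisor; it has finite complement in each fiber. The isomorphism $\o_Z(1)\cong\omega_{U/S}^{\otimes m'}(m'\Delta)$ on the generic fiber extends over every test trait. So it extends in codimension 1, hence over $U$. Over $S_\q$ we recover the KSBA family.\qed
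\end{say}

\subsection*{Gluing}

Here we prove (\ref{ext}) when $X$ is not normal. Let $\bar X\to X$ be the normalization, $\bar C\subset\bar X$ the conductor and $\iota:C\to\bar X$ the normalization of $\bar C$. The curve $C$ is a double cover of the normalization $C'$ of the double curve of $X$. Over each component of $C'$ this cover is either the quotient by an involution $\tau$, or, in characteristic 2, the Frobenius; in the latter case put $\tau={\rm id}$. Choose an even $r$ such that $rL$ is Cartier on $X$. Then $\tau$ preserves the different on $C$, and it acts on $\iota^*(rL)=r(K_C+\diff)$.

\begin{say}[The relation]\label{glue.rel}
Apply (\ref{ext.normal}) to the components of $(\bar X,\bar C+\Delta)$. Let $(Z,\cL)\to S$ be the disjoint union of the resulting families. We may assume that $S$ is regular and that the closure of $(\iota,\iota\tau)(C)$ in $Z\times_SZ$ is flat over $S$. Let $\cY$ be the normalization of $Z$ and $\cC$ the normalization of this closure.

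For a test trait, let $C_R$ be the normalization of the closure of $\bar C$ in the stable model. By adjunction it is the stable model of $(C,\diff)$, so $\tau$ acts on it, preserving $L|_{C_R}$. It follows that the two maps $\cC\to\cY$ are finite. It also follows that the isomorphism between the two pull-backs of $\cL$ extends from $C$ to $\cC$, as this can be checked in codimension 1. We get a closed, symmetric relation on the total space of $\cL^{-1}$ over $\cY$, which is finite over both factors.
\medskip

\ref{glue.rel}.1 {\it Claim.} The classes of the equivalence relation that it generates have bounded size.
\medskip

We check this on a geometric fiber, using a test trait. By (\ref{hull}) the fiber has the same points as its hull $Y_0$. Let $B\subset Y_0$ be the limit of $\bar C$, and $B^\nu$ its normalization. This is also the normalized special fiber of $C_R$, so $\tau$ acts on it. Call a point of $B^\nu$ {\it special} if its coefficient in the different is 1. At such a point the Poincar\'e residue trivializes $\cL$, and $\tau$ preserves the special points and these trivializations. Their number is bounded in terms of $\deg\cL|_C$.

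Suppose that two points of $B^\nu$ have the same image $y\in Y_0$. Consider the normalized branches of the henselization of $Y_0$ at $y$. They are connected to each other through double curves, since $Y_0$ is $S_2$. Each is a log canonical surface germ, so it has at most two reduced boundary branches. As $B$ has two branches at $y$, the surface germs form a chain with the branches of $B$ at the two ends, and each germ has exactly two reduced boundary branches. Such a germ is either smooth, or is resolved by a chain of rational curves, all with coefficient 1 in the crepant boundary \cite[Section 3.3]{sing}. The two residues on each curve of the chain are opposite, and $r$ is even. So both points are special, and they give the same trivialization of $\cL$ at $y$.

Thus a class that meets the fiber of $\cL^{-1}$ over a special point consists of vectors over special points, all with the same residue coordinate. Every other class has at most two elements. This proves the claim.
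\end{say}

\begin{say}[End of the proof of (\ref{ext})]
By (\ref{glue.rel}.1) the equivalence relation is a finite union of composites of the generating relation, so it is closed. Over $S_\q$, the scheme $\cY$ is the normalization of the KSBA family of $(X,\Delta)$, which supplies invariant sections without common zeros. By (\ref{quot}), locally on $S$, the invariant sections of the powers of $\cL$ have no common zeros on $\cY$.

A section on $\bar X$ descends to $X$ iff its restriction to $C$ descends to $C'$ at the generic points. So the square of an invariant section descends. Let ${\mathcal A}$ be the algebra of those sections of powers of $\cL$ on $\cY$ whose restriction to $\bar X$ descends to $X$. The full section algebra is finite over ${\mathcal A}$, hence ${\mathcal A}$ is finitely generated. We get a finite morphism $\cY\to\cX:=\proj_S{\mathcal A}$. A power of $\cL$ descends to $\cX$, and the generic fiber is $X$.

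Outside a subset that is finite over $S$, the curve $\cC$ is smooth over $S$ and is embedded in the smooth locus of $\cY\to S$. There, the cover $C\to C'$ extends to a flat double cover $\cC\to\cC'$ of smooth curves over $S$. This is clear for the Frobenius. For an involution it holds since the quotient of a smooth curve over a regular base by a finite group is smooth \cite[Notes on Chapters 8 and 10]{KM}. By construction, $\o_\cX$ is there the kernel of $\o_\cY\to\o_\cC/\o_{\cC'}$. The last sheaf is flat over $S$. Hence, outside a subset that is finite over $S$, the scheme $\cX$ is flat, and its fibers are obtained from those of $\cY$ by pinching along double covers. So they have only nodes in codimension 1.

The hulls of the geometric fibers of $\cX$ are therefore demi-normal, and they are connected since the double curves persist. Their normalizations, with boundary, are those of the fibers of $Z$, so they are stable pairs. The isomorphism (\ref{fam}.3) holds on the generic fiber and at the generic points of all fibers, hence on $U$. Finally we flatten $\cX$ by blowing up $S$. This does not change $U$, or the KSBA family over $S_\q$.\qed
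\end{say}

\subsection*{Positivity}

In this section we work over an uncountable, algebraically closed field of characteristic $p$. We let $C$ be a smooth, projective curve of genus $g$, and $\Phi$ a general fiber of a morphism to $C$.

\begin{lem}\label{frob}
Let $X\to C$ be a morphism from a normal, projective variety, whose geometric generic fiber is a normal variety of dimension $j\in\{1,2\}$.
\begin{enumerate}
\item Let $H$ be a nef Cartier divisor that is very ample over $C$. Then $|K_X+9H+9\Phi|$ separates points and tangent vectors on the smooth locus of a general fiber.
\item Let $L$ be a relatively ample $\q$-divisor and $\alpha$ a real number such that $N:=L+\alpha\Phi$ is nef. Then $(K_{X/C}+cN)\cdot N^j\geq0$ for some $c>0$.
\end{enumerate}
\end{lem}

Proof. (1) The divisor $A:=H+\Phi$ is ample. If $x$ is a smooth point of $\Phi$ then $A\cdot\Gamma\geq\operatorname{mult}_x\Gamma$ for every curve $\Gamma$; use $H$ for vertical curves and $\Phi$ for horizontal ones. So $9A-4E$ is ample on the blow-up of one or two such points, where $E$ is the exceptional divisor. Let $I$ be the ideal of a subscheme of length 2 supported at these points. Since $\dim X\leq3$, we have $\mm_x^{4q}\subset(\mm_x^2)^{[q]}$. By Serre vanishing on the blow-up, the sections of $\omega_X(9qA)$ thus surject onto its quotient by $I^{[q]}$, for $q=p^e\gg1$. The trace map $F^e_*\omega_X(9qA)\to\omega_X(9A)$ is onto at smooth points and maps multiples of $I^{[q]}$ to multiples of $I$. This gives (1).

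(2) Choose $r$ such that $rL$ is very ample over $C$. Let $X_q$ be the normalized base change by the Frobenius of degree $q$. The base still has genus $g$, and $K_{X_q/C}$ is at most the pull-back of $K_{X/C}$. Apply (1) to $H=rL+\lceil qr\alpha\rceil\Phi$ on $X_q$. We get that $K_{X_q/C}+9H+(2g+7)\Phi$ is numerically equivalent to an effective divisor. Intersect with the pull-back of $N^j$, divide by $q$ and let $q\to\infty$.\qed

\begin{lem}\label{subadj}
Let $X\to C$ be as in (\ref{frob}), with $j=2$. Let $\Delta$ be a boundary such that $K_X+\Delta$ is $\q$-Cartier, and $\sigma$ a section that gives a log canonical center of the geometric generic fiber. Assume that some log resolution of the latter is defined over the function field of $C$, together with all the strata of its boundary. Then $(K_{X/C}+\Delta)\cdot\sigma\geq0$.
\end{lem}

Proof. Take a dlt modification $Y\to X$ as in the proof of (\ref{unique}). The crepant boundary on $Y$ is effective. If no exceptional divisor dominates $\sigma$ then $\sigma$ is a transversal intersection of two boundary components with coefficient 1. Using adjunction twice, we see that $(K_{X/C}+\Delta)|_\sigma$ is effective.

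Otherwise let $P$ be the minimal resolution of an exceptional divisor that dominates $\sigma$. By adjunction $K_{P/C}+\Delta_P\equiv b\Phi$, where $\Delta_P$ is effective and $b=(K_{X/C}+\Delta)\cdot\sigma$. By our assumption the generic fiber of $P$ is smooth and geometrically connected, and the horizontal part of $\Delta_P$ consists of sections with coefficients $\leq1$. Push forward to a relatively minimal model. If the fibers have genus 1 then $b\geq0$ by the canonical bundle formula \cite{BM}. If they have genus 0 then the horizontal part of $\Delta_P$ is a convex combination of sums $\sigma_1+\sigma_2$ of two distinct sections. On a $\p^1$-bundle, $K_{P/C}+\sigma_1+\sigma_2\equiv(\sigma_1\cdot\sigma_2)\Phi$. So again $b\geq0$.\qed

\begin{prop}\label{nef}
For a hull-stable family over $C$ the line bundle $\cL$ is nef. Hence $\lambda$ is nef on every projective base.
\end{prop}

Proof. We make finite base changes as needed and pass to a component $(X,\Delta)$ of the normalization, including the conductor in $\Delta$. The geometric generic fiber is then normal and log canonical. The fibers are reduced, so $X$ stays normal under further base changes. Set $L:=K_{X/C}+\Delta$ and let $\alpha$ be the smallest real number such that $N:=L+\alpha\Phi$ is nef. Assume that $\alpha>0$.

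Since $K_{X/C}\equiv N-\alpha\Phi-\Delta$, we get from (\ref{frob}.2) that $(c+1)N^3\geq\alpha N^2\cdot\Phi>0$. So $N$ is big.

Next suppose that $N^2\cdot P=0$ for a surface $P\subset X$, necessarily horizontal. We may assume that the normalization $P^\nu$ has smooth, geometrically connected generic fiber. Write $N\equiv A+E$, with $A$ ample and $E$ effective. Then $P\subset\supp E$, so $P$ has coefficient 1 in $\Delta+tE$ for some $t\geq0$. By adjunction, on $P^\nu$ we have
$$
K_{P^\nu/C}\cdot N\leq(L+tE)\cdot N=-\alpha\,\Phi\cdot N-tA\cdot N<0.
$$
This contradicts (\ref{frob}.2). Thus $N$ is big on every surface.

By \cite{Bir}, the augmented base locus of a nef ${\mathbb R}$-divisor is the union of the subvarieties on which it is not big. As $N$ is not ample, this locus is here a nonempty, finite union of curves. Let $\sigma$ be one of them; we may assume that it is a section. Choose a small ample $A$ such that $N-A$ is a $\q$-divisor whose stable base locus has dimension 1. Note that $(N-A)\cdot\sigma<0$.

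Let $E_1,\dots,E_l$ be general members of a fixed, sufficiently divisible multiple of $N-A$. They contain $\sigma$, and have no components in common with each other, with $\Delta$ or with a fiber. Let $t\geq0$ be the log canonical threshold of $\sum E_i$ with respect to $\Delta$, at the point given by $\sigma$ on the geometric generic fiber. Then $t=O(1/l)$, while the multiplicities of the $E_i$ on this fiber are bounded. For $l\gg1$, the divisor $\Delta':=\Delta+t\sum E_i$ is thus a boundary, the new coefficients are $<1$, and $\sigma$ gives a log canonical center. After a base change (\ref{subadj}) applies. But $L\cdot\sigma<0$ and $E_i\cdot\sigma<0$, a contradiction.\qed

\begin{prop}\label{big}
Consider a hull-stable family over a projective variety $W$. Assume that, on a dense open subset, each stable pair occurs only finitely many times. Then $\lambda$ is big.
\end{prop}

Proof. After an alteration there is a dense open $W^0$ over which the normalizations of the fibers are disjoint unions of the fibers of flat families $(X_i,\Delta_i)\to W^0$ of normal stable pairs. We include the conductor in $\Delta_i$. We may assume that $\cL$ is very ample on the normalizations considered below, and that $\omega_{X_i/W^0}\otimes\cL^9$ and its direct image commute with base change. We may also assume that each stable pair occurs finitely many times over $W^0$.

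Take $w\in W^0$ and, for each $i$, six sections of $\omega\otimes\cL^9$ on $X_{i,w}$ that define an injective immersion of the smooth locus into $\p^5$. Record the Chow forms of the images of $X_{i,w}$ and of $a\Delta_{i,w}$. This gives a constructible set $G\subset W^0\times\Pi$, where $\Pi$ is a finite union of products of projective spaces.
\medskip

\ref{big}.1 {\it Claim.} $G\to\Pi$ has finite fibers.
\medskip

The Chow form determines the image of $X_{i,w}$. The normalization of the image maps to $X_{i,w}$, by the graph argument in (\ref{cover}). So $X_{i,w}$ is obtained from a fixed surface by contracting negative curves, of which there are countably many. The boundary is then determined up to finitely many choices. So is the gluing, since $(C,\diff)$ has finitely many automorphisms and the only inseparable double cover of a curve is the Frobenius. Thus the fibers are countable and constructible, hence finite.
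\medskip

Fix ample divisors $A$ on $W$ and $A'$ on $\Pi$. There is a constant $c$ such that $A\cdot C\leq cA'\cdot C$ for every curve $C\to W\times\Pi$ whose generic point lies in $G$. Indeed, by (\ref{big}.1), $A'$ is big on each irreducible component of the closure of $G$. This gives the inequality for curves not contained in a smaller closed subset, and we conclude by Noetherian induction.

Now let $C\to W$ be a curve that meets $W^0$. Write $(X_i,\Delta_i)$ also for the components of the normalized family over $C$, and $L_i$ for their relative log canonical divisors. They are nef by (\ref{nef}), and $\lambda\cdot C=r^3\sum L_i^3$. Make a Frobenius base change of degree $q$. By (\ref{frob}.1), six general members of $|K_{X_i}+9\cL+9\Phi|$ give an injective immersion of the smooth locus of the geometric generic fiber. This lifts the curve to one whose generic point is in $G$.

Adding $\Delta_i$ to these members, we get divisors in the nef class
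$$
N_i:=(9r+1)L_i+(2g+7)\Phi.
$$
On a resolution of the base locus, let $H_i$ be the moving part of the six members. Then $N_i-H_i-\Delta_i$ is effective, where $\Delta_i$ stands for the birational transform. So $H_i^3$ and $H_i^2\cdot\Delta_i$ are at most $N_i^3$. The degrees of the curves of Chow forms are $H_i^3$ and $aH_i^2\cdot\Delta_i$. Moreover $N_i^3$ is $(9r+1)^3q$ times the original $L_i^3$, plus a term independent of $q$. Dividing by $q$ and letting $q\to\infty$, we obtain that
$$
A\cdot C\leq c'\,\lambda\cdot C,
$$
with $c'$ independent of $C$.

Set $e:=\dim W$, and apply this to general complete intersection curves in the class $(\lambda+tA)^{e-1}$, for small rational $t>0$. If $\lambda$ has numerical dimension $\nu<e$, then the left side is at least a constant times $t^{e-1-\nu}$, and the right side is $O(t^{e-\nu})$. This is impossible, so $\lambda$ is big.\qed

\subsection*{The moduli space}

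Given a hull-stable family over $T$, let $\cR\subset\LL\times\LL$ be the closed equivalence relation (\ref{closed}). A section of a power of $\lambda$ is {\it invariant} if, as a function on $\LL$, it is constant on the classes of $\cR$.

\begin{lem}\label{curves}
Assume that $T$ is projective over $\z$ and that the family is a KSBA family over $T_\q$. Then $\cR$ satisfies the assumptions (1--2) of (\ref{quot}).
\end{lem}

Proof. A power of $\lambda$ descends to an ample line bundle on the KSBA space \cite{PX}. Its sections are invariant, which gives (\ref{quot}.2).

A proper curve in $\LL$, disjoint from the zero section, maps to a curve in $T$ on which $\lambda$ has degree 0. Over this curve all the stable pairs are isomorphic. This follows from \cite{PX} in characteristic 0, and from (\ref{big}) and (\ref{closed}) in characteristic $p$. After a finite, normal cover $C$, the generic fiber is that of a constant family. By (\ref{unique}.2), the isomorphisms of the fibers then trivialize $\lambda|_C$. Our curve is a section of the trivial bundle, hence constant. So it lies in a single class.\qed

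\begin{thm}\label{semiample}
For a hull-stable family over a reduced, projective ${\mathbb F}_p$-scheme $T$, the CM line bundle is semiample.
\end{thm}

Proof. We use induction on $\dim T$. Assume first that $T$ is normal and integral.

If some stable pair occurs at only finitely many geometric points of $T$ (and at least at one), then the same holds on a dense open set, by (\ref{closed}) and the semicontinuity of fiber dimension. In this case $\lambda$ is nef and big by (\ref{nef}) and (\ref{big}). By Keel's theorem \cite[0.2]{Keel}, it is semiample iff it is semiample on the union of the subvarieties where it is not big. This locus has smaller dimension, so induction applies.

Otherwise every isomorphism class is a closed subset of positive dimension, so it meets a fixed ample divisor $W\subset T$. By (\ref{closed}) there is then a normal, projective variety $T'$, with a surjection to $T$ and a morphism to $\red W$, such that the two pulled back families have isomorphic stable pairs over the generic point. By (\ref{unique}.2) the two pull-backs of $\lambda$ are isomorphic in codimension 1, hence isomorphic. By induction they are semiample. Since $T$ is normal, $\lambda$ is semiample on $T$ \cite[2.10]{Keel}.

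In general, let $T^\nu\to T$ be the normalization. We proved that $\lambda$ is semiample on $T^\nu$. By (\ref{curves}) and (\ref{quot}), the invariant sections have no common zeros on $T^\nu$. An invariant section is constant on the geometric fibers of $T^\nu\to T$, so its $p^e$th power descends to $T$ for $e\gg1$.\qed

\begin{say}[Proof of (\ref{main})]
By \cite{HK}, the stable pairs of volume $v$ over all algebraically closed fields occur as geometric fibers of a family of finite type over $\z$. The set of stable fibers is constructible: spread out a log resolution of the normalization of the geometric generic fiber, and use Noetherian induction. So we may assume that all the fibers are stable.

Apply (\ref{ext}) to the geometric generic fiber over each irreducible component of the base. The resulting family contains the fibers over a dense open subset of that component. By Noetherian induction we get a hull-stable family over a reduced, projective $\z$-scheme $T$, in which every stable pair of volume $v$ occurs. It is a KSBA family over $T_\q$.

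The CM line bundle is semiample on $T_\q$ by \cite{PX}, and on the fibers of characteristic $p$ by (\ref{semiample}). So it is semiample on $T$ by (\ref{wit}.1). Let $A'$ be the ring of invariant sections and set
$$
M:=\proj A'.
$$
By (\ref{curves}) and (\ref{quot}), $M$ is projective over $\z$, and $T\to M$ is a surjective morphism whose geometric fibers are the isomorphism classes. This identifies the points of $M$ and proves (2). The sections that come from the KSBA space give a finite morphism from $M_\q$ to it. This is bijective on geometric points, proving (3).

Given a hull-stable family over $S$, the pairs $(s,t)$ with isomorphic stable pairs form a closed subset of $S\times T$ by (\ref{closed}). Let $S'\subset S\times M$ be its reduced image. The projection $S'\to S$ is proper and bijective on geometric points, so it is a finite universal homeomorphism. This proves (1).

Finally let $M_1$ be another projective scheme with these properties. By (1) there is a finite universal homeomorphism $T'\to T$ such that $T'$ maps to both $M$ and $M_1$. Its image in $M\times M_1$ is proper over both factors, and is bijective on geometric points over each of them.\qed
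\end{say}

\subsection*{Log canonical models}

For $p>5$ the next result follows from the general 3-dimensional minimal model program. For small $p$ we check that only the flips of \cite{HW, TY} are needed.

\begin{prop}\label{mmp}
If $K$ has residue characteristic $p>0$ then the log canonical model (\ref{lcmodel}) exists.
\end{prop}

Proof. Take a normal, projective model with an ample $\q$-divisor $A$ that extends $K_X+\Delta$. By \cite{CP, KW} it has a log resolution $g$, with source $\cY$, and an effective exceptional $\q$-divisor $E$ such that $H:=g^*A-E$ is ample. Let $\Theta$ be the birational transform of $\Delta$ plus the reduced divisor formed by the exceptional divisors and the components of the special fiber. Since $(X,\Delta)$ is log canonical and the special fiber is principal,
$$
K_\cY+\Theta\sim_\q H+G,\quad\mbox{where }G\geq0\mbox{ and }\supp G\subset\lfloor\Theta\rfloor.
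$$
Run the $(K_\cY+\Theta)$-MMP over $\o_K$ with scaling of $H$, keeping the same notation at each step. The special fiber is contained in $\lfloor\Theta\rfloor$, so the cone theorem follows from the one for surfaces. If a curve $C$ spans the ray to be contracted then $H\cdot C>0$, hence $G\cdot C<0$. So $P\cdot C<0$ for some component $P$ of $\lfloor\Theta\rfloor$. For $\q$-factorial dlt 3-folds over $\o_K$, such rays can be contracted and special termination holds, in every residue characteristic \cite[Section 4]{TY}. If the contraction is small, then its flip exists provided that another component of $\lfloor\Theta\rfloor$ is positive on $C$ \cite[3.34]{TY}.

If $P$ is vertical then some other vertical component is positive on $C$, since $\cY_0\cdot C=0$. If $P$ is horizontal and the contraction is small, let $P'$ be a vertical component that contains $C$. The pair $(\cY,P+P')$ is dlt and has no log canonical center of dimension 0. By adjunction, the curves in the restriction of $P'$ to the normalization of $P$ are therefore disjoint from each other. The curves over $C$ are contracted by a birational morphism of this surface, so they have negative self-intersection. Hence $P'\cdot C<0$, and we are back in the vertical case.

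All the flipping curves lie in $\lfloor\Theta\rfloor$, so the program ends with $K_\cY+\Theta$ nef. On the generic fiber this divisor is the pull-back of $K_X+\Delta$. By adjunction, its restriction to the hull of $\red\cY_0$ is the log canonical divisor of a semi-log-canonical surface pair. It is nef, hence semiample \cite{Tan}. By (\ref{hull}) it is semiample on $\cY_0$, and by (\ref{wit}.1) it is semiample over $\o_K$. The associated contraction is the log canonical model.\qed

\subsection*{Quotients}

\begin{say}\label{wit}
We use the following two theorems of Witaszek. In characteristic $p$ they are due to Cascini--Tanaka \cite{CT} and to Koll\'ar \cite{quot}, respectively.
\begin{enumerate}
\item \cite[1.2]{Wit2} A line bundle on a scheme $X$, proper over an excellent base, is relatively semiample iff it is relatively semiample on $X_\q$ and semiample on each fiber of positive characteristic.
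\item \cite[1.4]{Wit1} Let $X$ be separated and of finite type over an excellent base. The geometric quotient of $X$ by a finite, set-theoretic equivalence relation exists as an algebraic space if it exists for $X_\q$.
\end{enumerate}
\end{say}

\begin{lem}\label{quot}
Let $B$ be affine and of finite type over $\z$, let $T$ be reduced and projective over $B$, and let $\lambda$ be a semiample line bundle on $T$. Let $\LL$ be the total space of $\lambda^{-1}$ and $\cR\subset\LL\times_B\LL$ a closed, ${\mathbb G}_m$-invariant equivalence relation that relates zero vectors only to zero vectors. Assume that
\begin{enumerate}
\item every irreducible, proper curve in a geometric fiber of $\LL\to B$ that misses the zero section lies in a single class, and
\item the invariant sections of the positive powers of $\lambda$ have no common zeros on $T_\q$.
\end{enumerate}
Then these sections have no common zeros on $T$, and they generate an $\o_B$-algebra $A'$ of finite type. Two geometric points have the same image under $T\to\proj A'$ iff some nonzero vectors over them are related.
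\end{lem}

Proof. We may assume that $B$ is the reduced image of $T$. The ring $A:=\o_B\oplus\bigoplus_{j>0}H^0(T,\lambda^j)$ is finitely generated. The morphism $\LL\to\spec A$ is proper and surjective, and its fibers away from the vertex are geometrically connected. By (1) each of these fibers lies in one class. So the image of $\cR$, together with the diagonal, is a closed equivalence relation on $\spec A$. It is a cone in which only the vertex lies over the vertex. Hence it is finite over both factors.

By (2), $\spec A_\q$ has a finite, invariant morphism to an affine scheme, so its geometric quotient exists \cite[Lemma 17]{quot}. By (\ref{wit}.2) the quotient of $\spec A$ exists. It is the target of a finite surjection from an affine scheme, so it is affine by Chevalley's theorem. Its coordinate ring is thus the ring of invariants $A'$, which is graded. Since $A$ is finite over $A'$, the invariant sections have no common zeros. The last assertion holds because the geometric fibers of $\spec A\to\spec A'$ are the equivalence classes.\qed

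\end{document}
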